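\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Op}{Op}
\numberwithin{equation}{section}

\title[Whitham--Boussinesq systems beyond long waves]{Full justification of Whitham--Boussinesq systems without the long wave assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

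\begin{document}

\begin{abstract}
The Whitham equation and the Whitham--Boussinesq systems retain the exact dispersion of water waves in order to describe waves that are not long, but their known error estimates improve on linear theory only for long waves. We remove this restriction. For smooth integrable data of size $\ve$, we prove that one-dimensional gravity water waves over a flat bottom exist up to time $T/\ve^3$, for any $T$. On this whole interval they are approximated by two Whitham--Boussinesq systems, and by a pair of Whitham equations, with an error $\mathcal O(\ve^{2-\nu})$ for any $\nu>0$. The exponent $2$ is optimal. In comparison, the error of linear theory is of order $\ve^{3/2}$, and that of the KdV and Boussinesq models is of order $\ve$.

We also show that the wave fronts are governed by the KdV equation with a Dirac mass as initial datum. In particular, a KdV soliton emerges from every small hump of positive volume released from rest.
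\end{abstract}

\maketitle

\section{Introduction}

\subsection{Full dispersion models}
Consider an irrotational ideal fluid over a flat bottom, with one horizontal dimension and no surface tension. Depth and gravity are normalized to one. The surface elevation $\eta$ and the trace $\psi$ of the velocity potential satisfy
\begin{equation}\label{WW}
\partial_t\eta=G[\eta]\psi,\qquad
\partial_t\psi=-\eta-\frac12\psi_x^2+\frac{(G[\eta]\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},\qquad x\in\R,
\end{equation}
where $G[\eta]$ is the Dirichlet--Neumann operator. Our unknown is $U=(\eta,v)$ with $v=\psi_x$. We also set
\[
\cT=\frac{\tanh D}{D},\qquad w=\cT v,\qquad u^\pm=\tfrac12\big(\eta\pm\sqrt{\cT}v\big).
\]

Whitham \cite{Wh} proposed to combine the exact linear part of \eqref{WW} with the shallow water nonlinearity. With one equation for each direction, his model is
\begin{equation}\label{W}
\partial_tu^\pm\pm\sqrt\cT\partial_xu^\pm\pm\tfrac32u^\pm\partial_xu^\pm=0 .
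\end{equation}
The same principle leads to the Whitham--Boussinesq system of Hur and Pandey \cite{HP},
\begin{equation}\label{HP}
\partial_t\eta+\partial_xw+\partial_x(\eta w)=0,\qquad \partial_tw+\cT\partial_x\eta+w\partial_xw=0,
\end{equation}
and to the Hamiltonian system of Dinvay, Dutykh and Kalisch \cite{DDK},
\begin{equation}\label{DDK}
\partial_t\eta+\partial_xw+\cT\partial_x(\eta w)=0,\qquad \partial_tw+\cT\partial_x\eta+\cT(w\partial_xw)=0 .
\end{equation}
We regard \eqref{WW}--\eqref{DDK} as four evolution equations for $U$. They have the same linearization, whose solution is denoted by $U_\lin$.

\subsection{Full justification}
To justify a model, one shows that water waves and solutions of the model exist on a relevant time interval and stay close there \cite{La}. For the models above, this has been done in the shallow water scaling
\begin{equation}\label{scaling}
U(t,x)=\ve\,\mathsf U(\mathsf t,\sqrt\mu x),\qquad \mathsf t=\sqrt\mu\,t,\qquad 0<\mu\le1 .
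\end{equation}
Existence for $\mathsf t\lesssim1/\ve$ is due to Alvarez-Samaniego and Lannes \cite{AL} for \eqref{WW}, and to Paulsen \cite{Pa} for \eqref{HP} and \eqref{DDK}. The last system was also treated by Emerald \cite{Em3}. Emerald's consistency method \cite{Em1,Em2} then bounds the error on $\mathsf U$ by $\mathcal O(\ve\mu\mathsf t)$.

At the end of the interval this bound is $\mathcal O(\mu)$, which is small only for long waves. For $\mu=1$, the linear equation satisfies the same bound. Nevertheless, simulations and experiments \cite{MKD,Ca} indicate that full dispersion models remain accurate outside the long wave regime. Klein, Linares, Pilod and Saut \cite{KLPS} identify the wider range of frequencies as the apparent advantage of the Whitham equation over KdV, and point out that it is difficult to quantify. \emph{The purpose of this paper is to quantify it, by justifying \eqref{W}--\eqref{DDK} for $\mu=1$ up to the time at which solitary waves form.}

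\subsection{Former well-posedness results}
For $\mu=1$ and data of size $\ve$, Harrop-Griffiths, Ifrim and Tataru \cite{HIT} proved that solutions of \eqref{WW} exist for a time of order $\ve^{-2}$. We do not know of a longer lifespan in the literature, even for localized data. In infinite depth such data give global solutions \cite{AD,IP}, but in finite depth the low frequencies obey the KdV equation and may form solitons. The time scale for this is $\ve^{-3}$, as suggested by the formal analysis of Hammack and Segur \cite{HS}. For the KdV equation itself, Ifrim, Koch and Tataru \cite{IKT} proved dispersive decay up to that scale. The rigorous derivations of KdV from \eqref{WW}, such as \cite{Cr,SW,BCL}, start from long wave data.

As for the models, small solutions of \eqref{DDK} are global \cite{DST}, and those of \eqref{W} exist for a time of order $\ve^{-2}$ \cite{EW}. In the scaling \eqref{scaling}, Pilod, Selberg, Taki and Tesfahun \cite{PSTT} reached $\mathsf t\sim\mu^{\frac14-}\ve^{-\frac54+}$ for \eqref{W} and \eqref{HP}. Kamet and Tesfahun \cite{KT} reached $\mathsf t\sim\mu^{\frac13}\ve^{-\frac43}$ for \eqref{W} and for a system with surface tension. These results concern existence only.

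\subsection{Main results}

\begin{thm}\label{main}
Let $n_0\in\mathbb N$ and $\nu>0$. There is an integer $s\ge n_0$ with the following property. For every $T>0$ there are $\ve_0,A>0$ such that, if
\[
\|U_0\|_{W^{2s,1}(\R)}\le\ve\le\ve_0,
\]
then each of \eqref{WW}--\eqref{DDK} has a unique solution $U\in C([0,T/\ve^3];H^s(\R))$ with datum $U_0$, and
\begin{equation}\label{bounds}
\|U(t)\|_{H^s}\le A\ve,\qquad \|U(t)\|_{W^{n_0,\infty}}\le A\ve^{1-\nu}\jb t^{-1/3}.
\end{equation}
Moreover, if $U$ solves the water wave equations \eqref{WW} and $U'$ solves any of \eqref{W}--\eqref{DDK}, then
\begin{equation}\label{error}
\sup_{0\le t\le T/\ve^3}\|U(t)-U'(t)\|_{H^{n_0}}\le A\ve^{2-\nu}.
\end{equation}
\end{thm}

The second result identifies the nonlinear effect that the models capture. Let $\delta_0$ be the Dirac mass. The KdV equations
\begin{equation}\label{KdV}
\partial_\tau q^\pm\pm\big(\tfrac16\partial_y^3q^\pm+\tfrac32q^\pm\partial_yq^\pm\big)=0
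\end{equation}
are globally well-posed in $H^{-5/8}(\R)$ \cite{KPV,CKSTT}, and this space contains $\delta_0$.

\begin{thm}\label{front}
Let $U_0=\ve(\zeta_0,v_0)$, where $(\zeta_0,v_0)\in W^{2s,1}(\R)$ is fixed. Set $M_\pm=\frac12\int(\zeta_0\pm v_0)\,dx$, and let $q^\pm$ and $q^\pm_\lin$ solve \eqref{KdV} and its linearization with datum $M_\pm\delta_0$. Then, for each of \eqref{WW}--\eqref{DDK} and every $T>0$,
\begin{equation}\label{front1}
\sup_{0\le t\le T/\ve^3}\Big\|\eta-\eta_\lin-\ve^2\sum_\pm(q^\pm-q^\pm_\lin)\big(\ve^3t,\ve(x\mp t)\big)\Big\|_{L^2_x}=o(\ve^{3/2})
\end{equation}
as $\ve\to0$. In addition, for every $\tau>0$,
\begin{equation}\label{front2}
\ve^{-2}\eta\big(\tau/\ve^3,\ \tau/\ve^3+y/\ve\big)\longrightarrow q^+(\tau,y)\quad\text{in }L^2_{\rm loc}(\R_y).
\end{equation}
\end{thm}

\begin{cor}\label{soliton}
If $M_+>0$, then with $t=\tau/\ve^3$ we have, in $L^2_{\rm loc}(\R_y)$,
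\[
\lim_{\tau\to\infty}\lim_{\ve\to0}\ \ve^{-2}\eta\Big(t,\big(1+\tfrac38M_+^2\ve^2\big)t+\frac y\ve\Big)=\tfrac34M_+^2\sech^2\big(\tfrac34M_+y+\tfrac12\log2\big).
\]
\end{cor}

\begin{remark}
The exponent $2$ in \eqref{error} cannot be increased: the quadratic terms of the models differ from those of \eqref{WW}, so an error of order $\ve^2$ already appears for $t\le1$. In the same way, the KdV equation and the $(a,b,c,d)$-Boussinesq systems make an error of order $\ve$, because their linear parts differ from that of \eqref{WW}. If $(M_+,M_-)\ne(0,0)$, then \eqref{front1} shows that the $L^2$ error of linear theory on $[0,T/\ve^3]$ is of exact order $\ve^{3/2}$. Thus \eqref{error} requires both the exact dispersion and the nonlinearity.
\end{remark}

\begin{remark}
In the scaling \eqref{scaling} with $\ve\le\mu\le1$, Theorem \ref{main} applies with $\ve/\sqrt\mu$ in place of $\ve$. It justifies the models for $\mathsf t\le T\mu^2/\ve^3$, with an $L^2$ error $\mathcal O(\ve^{1-\nu}\mu^{-3/4})$ on $\mathsf U$. The interval is longer than the one in \cite{Pa} by the factor $(\mu/\ve)^2$, and the error tends to zero with $\ve$ uniformly in $\mu$.
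\end{remark}

\subsection{Strategy and outline}
We treat the four equations together and separate two ranges of frequencies.

For $|\xi|\le\ve^{-\kappa}$, with $\kappa$ small, derivative losses are harmless. After rescaling to the KdV variables, the data are only bounded on the Fourier side. We therefore estimate space-time Fourier transforms pointwise, by a majorant that accounts for free waves and for their second harmonics. In this norm the quadratic terms gain almost a full derivative. This compensates for the fact that the models have the correct nonlinearity only at frequency zero. Fourier--Lebesgue norms were used for KdV by Gr\"unrock \cite{Gr}, and the reduction to sublevel sets of the phase is in the spirit of \cite{COS}.

Higher frequencies solve the linearized equation up to a very small error, as in Bony's paralinearization. We write this equation with the good unknown \cite{La} and add a cubic correction to the energy, as in \cite{AD,HIT}. The growth is then governed by $\int\|U\|_{W^{C,\infty}}^2dt$, which is small by dispersion.

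Section \ref{S2} reduces the four equations to a common form and proves the multilinear estimates. Section \ref{S3} contains the a priori estimates, and Section \ref{S4} the difference estimates. The main results are proved in Section \ref{S5}.

\subsection{Notation}
\begin{itemize}
\item $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $D=-i\partial_x$, $\jb\xi=(1+\xi^2)^{1/2}$, and $\cH=-i\operatorname{sgn}D$. The letter $\sigma$ denotes a sign. A \emph{multiplier} has a smooth symbol whose derivatives are all bounded by one power of $\jb\xi$.
\item The integer $s$ is large, and
\[
\kappa=25/s,\qquad R=\ve^{-\kappa},\qquad K=R/\ve .
\]
Note that $R^{-s}=\ve^{25}$.
\item $C$ denotes a constant that is \emph{independent of $s$}, $T$ and $\ve$. A \emph{fixed} number of derivatives is one that does not depend on $s$, and $C$ may depend on it. The constants in $\lesssim$ may depend on $s$ and $T$, but not on $\ve$.
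\item $\ve^{\alpha-}$ means $\ve^{\alpha-C\kappa}$. For $N\ge1$, $N^{\alpha\pm}$ means $N^{\alpha\pm C\kappa}$. We first choose $s$ large, and then $\ve$ small.
\end{itemize}

\section{Preliminary results}\label{S2}

\subsection{Pointwise estimates}
The function $\omega(\xi)=\xi\sqrt{\tanh\xi/\xi}=\xi-\xi^3/6+\mathcal O(\xi^5)$ is smooth and odd. For $\xi>0$ we have
\[
-4\omega^3\omega''=(\tanh\xi-\xi\sech^2\xi)^2+4\xi^2\tanh^2\xi\,\sech^2\xi ,
\]
and hence $-\omega''\sim\xi\jb\xi^{-5/2}$. Also $\omega'\sim\jb\xi^{-1/2}$. Estimating the region $|\xi|\le t^{-1/3}$ trivially, and applying van der Corput's lemma to dyadic pieces of the rest, we obtain for fixed $j$
\begin{equation}\label{disp}
\|e^{\pm it\omega(D)}f\|_{W^{j,\infty}}\lesssim\jb t^{-1/3}\|f\|_{W^{j+C,1}} .
\end{equation}

Set $\omega_\ve(k)=\ve^{-3}\omega(\ve k)$ and $\omega_0(k)=-k^3/6$, so that
\begin{equation}\label{taylor}
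\omega_\ve(k)=\ve^{-2}k+\omega_0(k)+\mathcal O(\ve^2|k|^5).
\end{equation}
If $1\le N\lesssim K$, then $\jb{\ve N}\lesssim N^\kappa$. Therefore, for $|p|,|p'|\lesssim N$,
\begin{equation}\label{point}
\omega_\ve'(p)\gtrsim\ve^{-2}N^{-\kappa},\qquad |\omega_\ve'(p)-\omega_\ve'(p')|\gtrsim N^{-3\kappa}|p^2-p'^2| .
\end{equation}

\subsection{Classical estimates}
Write $\cH_\eta f=G[\eta]\psi$ when $f=\psi_x$. We use two known facts.

\smallskip
\noindent\textbf{(DN)} (\cite[Chapter 3 and Appendix A]{La}.) For each $j$, the map $(\eta,f)\mapsto\cH_\eta f$ is $C^2$, with bounded derivatives, from a neighborhood of zero in $H^{j+C}\times H^{j+C}$ to $H^j$. Its derivative with respect to $\eta$ in the direction $\dot\eta$ is
\begin{equation}\label{shape}
-\cH_\eta\partial_x(B\dot\eta)-\partial_x(V\dot\eta),\qquad B=\frac{\cH_\eta f+\eta_xf}{1+\eta_x^2},\quad V=f-\eta_xB .
\end{equation}

\noindent\textbf{(LWP)} For large $s$ there is $c_s>0$ such that, if $\|U_0\|_{H^{s+3}}\le c_s$, each of the four equations has a unique solution in $C([0,c_s];H^s)$. See \cite[Theorem 4.16]{La} for \eqref{WW}, \cite{KLPS} for \eqref{W}, \cite{Pa} for \eqref{HP}, and \cite{DST} for \eqref{DDK}.

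\smallskip
We also need the standard fact that $\cH_\eta-\cH$ is smoothing, in the following form.

\begin{lemma}\label{smoothing}
If $\|\eta\|_{H^C}$ is below an absolute constant, then for every integer $r\ge1$,
\[
\|(\cH_\eta-\cH)f\|_{H^r}\le A_r(1+\|\eta\|_{H^{r+3}})\|f\|_{H^C}.
\]
\end{lemma}

\begin{proof}
The $L^2$ bound is given by (DN). The complex velocity is holomorphic and real on the bottom, so it extends by reflection to the region between the curves $z=x+i\eta(x)$ and $z^*=\bar z-2i$. On the surface, its product with $z_x$ is $\gamma=f-i\cH_\eta f$. Cauchy's formula gives
\[
\gamma+i\cH\gamma=\frac1{\pi i}\int\Big(\frac{z_x(x)}{z(x)-z(x')}-\frac1{x-x'}-\frac{z_x(x)}{z(x)-z^*(x')}\,\frac{\bar\gamma(x')}{\gamma(x')}\Big)\gamma(x')\,dx',
\]
where the last term is understood as a kernel acting on $\bar\gamma$. The imaginary part of the left side is $(\cH-\cH_\eta)f$. The first two terms in the bracket add up to $\partial_x\log\big(1+i\frac{\eta(x)-\eta(x')}{x-x'}\big)$. We use this expression when $|x-x'|\le1$. By the chain rule and interpolation in $L^\infty$, the $r$-th derivative in $x$ of each of the two kernels is bounded by
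\[
A_r|\partial_x^{r+1}\eta(x)|\jb{x-x'}^{-1}+A_r(1+\|\eta\|_{W^{r+2,\infty}})\jb{x-x'}^{-2}.
\]
The first term is a Hilbert--Schmidt kernel, and Young's inequality applies to the second.
\end{proof}

\subsection{Reduction to a common form}
Let $U$ solve one of the four equations on $[0,T_*]$, with $T_*\le T/\ve^3$, and assume that
\begin{equation}\label{H}
\|U(t)\|_{H^s}\le\ve^{1-\kappa}\quad\text{on }[0,T_*].
\end{equation}

\begin{Def}
The class $\cC$ consists of the functions obtained from $\eta$ and $v$ by at most $C$ of the following operations: linear combinations, products, multipliers of order at most $C$, the operator $\cH_\eta$, and composition with a function that is analytic near zero and vanishes there.

A function $r$ is \emph{negligible} if $\|r\|_{H^{s-C}}\lesssim1$ and $|\hat r(\xi)|\lesssim\ve^{25-}$ for $|\xi|\le R$.
\end{Def}

A negligible function is $\mathcal O(\ve^{25-})$ in $H^j$ for fixed $j$. Since $\|\widehat{fg}\|_{L^\infty}\le\|f\|_{L^2}\|g\|_{L^2}$, it remains negligible when multiplied by a function that is bounded in $H^{s-C}$.

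\begin{lemma}\label{expand}
If $f\in\cC$, then $\|f\|_{H^{s-C}}\lesssim\ve^{1-}$, $\partial_tf\in\cC$, and
\[
f=f^{(1)}+\dots+f^{(24)}+\text{negligible},
\]
where $f^{(n)}$ is an $n$-linear expression in $u^\pm$ built from sums, products and multipliers. In particular, $f^{(1)}=\sum_\sigma\ell_\sigma(D)u^\sigma$ for some multipliers $\ell_\pm$.
\end{lemma}

\begin{proof}
The bound follows from Lemma \ref{smoothing}. The claim on $\partial_tf$ follows from the equations and \eqref{shape}. A product of $25$ elements of $\cC$ is negligible, so it is clear that every operation other than $\cH_\eta$ preserves the existence of an expansion.

For $g=\cH_\eta f$ we use the identity of Ablowitz, Fokas and Musslimani \cite{AFM},
\[
\int e^{-ix\xi}\big[g\cosh(\xi(1+\eta))+if\sinh(\xi(1+\eta))\big]dx=0 .
\]
It follows from Green's formula for the potential and the harmonic function $e^{-ix\xi}\cosh(\xi(1+y))$, averaged against a test function of $\xi$. Put $d_j=1$ for even $j$ and $d_j=\tanh\xi$ for odd $j$. Expanding in powers of $\xi\eta$ gives
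\begin{equation}\label{AFM}
\hat g=-i\tanh\xi\,\hat f-\sum_{j\ge1}\frac{\xi^j}{j!}\Big(d_j\,\widehat{\eta^jg}+id_{j+1}\,\widehat{\eta^jf}\Big).
\end{equation}
The sum over $j\ge24$ is $\mathcal O(\ve^{25-})$ for $|\xi|\le R$, and is therefore negligible. Substituting \eqref{AFM} into itself $24$ times gives the expansion of $g$.
\end{proof}

Each of the four equations thus reads
\begin{equation}\label{diag}
\partial_tu^\sigma+i\sigma\omega(D)u^\sigma=\mathcal N^\sigma,\qquad \mathcal N^\sigma\in\cC,\quad(\mathcal N^\sigma)^{(1)}=0 .
\end{equation}
The quadratic part of $\mathcal N^\sigma$ is $\partial_x$ applied to a bilinear expression with smooth symbols. When these symbols are replaced by their values at the origin, it becomes
\[
\sigma\partial_x\Big(-\tfrac34(u^\sigma)^2+2\theta_0u^+u^-+\theta_0(u^{-\sigma})^2\Big).
\]
Here $\theta_0=0$ for \eqref{W}. For the other three equations $\theta_0=\frac14$, since their quadratic terms at frequency zero are $-\partial_x(\eta v,\frac12v^2)$. For \eqref{WW} this is read from \eqref{AFM}.

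We remove the last term by setting
\[
\tilde u^\sigma=u^\sigma-\tfrac12\theta_0(u^{-\sigma})^2 .
\]
Indeed, the quadratic part of $(\partial_t+i\sigma\omega(D))(u^{-\sigma})^2$ has the symbol $i\sigma(\omega(\xi_1)+\omega(\xi_2)+\omega(\xi))$, where $\xi=\xi_1+\xi_2$. As $\omega$ is odd, this is $i\sigma\xi$ times a function with bounded derivatives that equals $2$ at the origin. By iteration, $u^\pm$ can be expanded in terms of $\tilde u^\pm$ up to a negligible error.

Now pass to the KdV variables:
\begin{equation}\label{defa}
a^\sigma(\tau,k)=\ve^{-1}\,\widehat{\tilde u^\sigma}(\tau/\ve^3,\ve k),\qquad |k|\le K .
\end{equation}
From here on, all functions of $k$ are restricted to $|k|\le K$ and extended by zero. Define
\begin{gather*}
(\cL a)^\sigma=(\partial_\tau+i\sigma\omega_\ve)a^\sigma,\qquad Q(a,a')^\sigma=-\frac{3i\sigma}{8\pi}\,k\,(a^\sigma*a'^\sigma),\\
\Pi_m(a_1,\dots,a_n)(k)=\int_{k_1+\dots+k_n=k}m(k_1,\dots,k_n)\prod_j a_j(k_j).
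\end{gather*}
In an expression of degree $n\ge2$, discarding the input frequencies above $R$ creates a negligible error, by \eqref{H}. The rescaling multiplies a symbol of degree $n$ by $\ve^{2n-5}$. We have proved the following.

\begin{lemma}\label{reduced}
Under \eqref{H}, we have $\cL a=Q(a,a)+\sum_{n=2}^{24}P_n(a)+r$, with $|r|\lesssim\ve^{21-}$. Each component of $P_n(a)$ is a finite sum of terms $\Pi_m(a^{\sigma_1},\dots,a^{\sigma_n})$, where
\[
|m|\lesssim
\begin{cases}
\ve^{1-}|k|(|k_1|+|k_2|)&\text{if }n=2,\ \sigma_1=\sigma_2,\\
\ve^{0-}|k|&\text{if }n=2,\ \sigma_1\ne\sigma_2,\\
\ve^{2n-5-}&\text{if }n\ge3 .
\end{cases}
\]
\end{lemma}

\subsection{Multilinear estimates}\label{multi}
Let $b=1-\kappa$ and $I_k=\{p:|p-k/2|\le|k|/10\}$. With $\lambda$ dual to $\tau$, we introduce the majorants
\begin{gather*}
e_\sigma=\jb{\lambda+\sigma\omega_\ve(k)}^{-b},\qquad
z_\sigma=\frac{\one_{|k|\ge1}}{|k|}\int_{I_k}\jb{\lambda+\sigma\omega_\ve(p)+\sigma\omega_\ve(k-p)}^{-b}dp,\\
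W_\sigma=e_\sigma+z_\sigma,\qquad Z=|k|^{3-6\kappa}(z_++z_-).
\end{gather*}

\begin{Def}
Let $I=[\tau_0,\tau_1]$ with $|I|\le1$. For an interval $J\subset I$, put $\widetilde F_J(\lambda,k)=\int_Je^{-i\lambda\tau}F(\tau,k)\,d\tau$. Then
\[
\|F\|_Y=\sup_{J,\sigma,\lambda,k}\frac{|\widetilde F^\sigma_J(\lambda,k)|}{1+Z(\lambda,k)},\qquad \|a\|_X=\|a(\tau_0)\|_{L^\infty}+\|\cL a\|_Y .
\]
\end{Def}
\noindent If $\cL a$ is bounded, then $\|a\|_X$ depends continuously on $\tau_1$.

Everything in this subsection that involves only one sign also holds in the \emph{KdV case}, with the same proofs. By this we mean that $\omega_\ve$ is replaced by $\omega_0$, that $K=\infty$, and that only one value of $\sigma$ is kept, also in $Z$.

\begin{lemma}\label{linear}
For $\tau\in I$ and $J\subset I$,
\begin{gather}
|e^{i\sigma\tau\omega_\ve}a^\sigma(\tau,k)-e^{i\sigma\tau_0\omega_\ve}a^\sigma(\tau_0,k)|\lesssim\|\cL a\|_Y,\label{lin1}\\
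|\widetilde a^\sigma_J|\lesssim|I|^\kappa\|a\|_X\big(W_\sigma+\min(1,\ve|k|)W_{-\sigma}\big).\label{lin2}
\end{gather}
\end{lemma}

\begin{proof}
Let $|k|\ge1$, $p\in I_k$, and $\Omega=\sigma\omega_\ve(k)-\sigma'\omega_\ve(p)-\sigma'\omega_\ve(k-p)$. If $\sigma'=\sigma$, then \eqref{point} gives
\[
|\Omega|=\Big|\int_0^p\big(\omega'_\ve(y)-\omega_\ve'(y+k-p)\big)dy\Big|\gtrsim|k|^{3-3\kappa}.
\]
If $\sigma'=-\sigma$, it gives $|\Omega|\gtrsim(\ve|k|)^{-2}|k|^{3-\kappa}$, and we recall that $\ve|k|\lesssim|k|^\kappa$. Hence
\begin{equation}\label{Om}
|k|^{3-6\kappa}\jb\Omega^{-b}\lesssim1\ \text{ if }\sigma'=\sigma,\qquad |k|^{3-6\kappa}\jb\Omega^{-b}\lesssim\min(1,\ve|k|)\ \text{ if }\sigma'=-\sigma .
\end{equation}
In particular $Z(-\sigma\omega_\ve(k),k)\lesssim1$, which proves \eqref{lin1}.

Put $\lambda'=\lambda+\sigma\omega_\ve(k)$. By \eqref{lin1} and an integration by parts in $\tau$,
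\[
|\widetilde a^\sigma_J|\lesssim\|a\|_X\min\big(|I|,(1+Z)/|\lambda'|\big)\lesssim|I|^\kappa\|a\|_X\jb{\lambda'}^{-b}(1+Z).
\]
Since $\jb{\lambda'}^{-b}\jb{\lambda'-\Omega}^{-b}\lesssim\jb\Omega^{-b}(\jb{\lambda'}^{-b}+\jb{\lambda'-\Omega}^{-b})$, estimate \eqref{lin2} follows from \eqref{Om}.
\end{proof}

The \emph{density} of a real function $\phi$ on a set $E$ is $S=\sup_y|\{p\in E:|\phi(p)-y|\le1\}|$. Splitting the integral where $\jb{\lambda+\phi}=|E|/S$, we get for $0<\alpha<1$
\begin{equation}\label{dens}
\int_E\jb{\lambda+\phi}^{-1+\alpha}\lesssim S^{1-\alpha}|E|^\alpha .
\end{equation}

\begin{lemma}\label{sublevel}
Let $1\le N\lesssim K$ and $\phi=\sum_{j=1}^n\sigma_j\omega_\ve(p_j)$, where $|p_j|\lesssim N$ and $p_1+\dots+p_n$ is given.
\begin{itemize}
\item[(a)] If $n=2$ and $\sigma_1\neq\sigma_2$, the density is $\lesssim\ve^2N^{0+}$.
\item[(b)] If $n=2$ and $\sigma_1=\sigma_2$, the density on $\{|p_1^2-p_2^2|\ge r\}$ is $\lesssim N^{0+}/r$.
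\item[(c)] If $n=3$, the density on $\{\max_j\jb{p_j}\sim N\}$ is $\lesssim N^{-1+}$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (b), $\phi$ has at most two intervals of monotonicity, and \eqref{point} bounds its derivative from below.

In (c) we may assume that $N$ is large. If two signs differ, we fix the third variable and use (a), which gives $\ve^2N^{1+}\lesssim N^{-1+}$. Otherwise let $\Delta=\max_{i,j}|p_i^2-p_j^2|$ and $P=\max_j|p_j|$. If $\Delta\le2r$, then $p_j=\pm P+\mathcal O(r/N)$ for each $j$. The sum of three signs is not zero, so each choice of signs determines $P$ up to $\mathcal O(r/N)$. Thus $\{\Delta\le2r\}$ is covered by eight squares of side $\mathcal O(r/N)$. In particular, $\{\Delta\le1\}$ has area $\mathcal O(N^{-2})$. On $\{r\le\Delta\le2r\}$, we apply (b) to a pair that realizes $\Delta$ and integrate in the third variable. This gives $(r/N)N^{0+}/r$. Finally, there are $\mathcal O(\log N)$ dyadic values of $r\geq1$.
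\end{proof}

For dyadic $N\ge1$, let $*_N$ be the convolution in $(\lambda,k)$ restricted to input frequencies with $N\le\max(1,|k_1|,|k_2|)<2N$.

\begin{lemma}\label{conv}
We have
\begin{gather}
|k|\,W_\sigma*_NW_\sigma\lesssim N^{-1+}(1+Z),\label{c1}\\
|k|\,W_+*_NW_-\lesssim\min(N^{-1+},\ve^{1-}),\label{c2}\\
W_{\sigma_1}*\dots*W_{\sigma_n}\lesssim\ve^{3-n-}\qquad(3\le n\le24).\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
The convolution of $n$ copies of $\jb\lambda^{-b}$ is $\mathcal O(\jb\lambda^{-1+n\kappa})$. After convolving in $\lambda$, we are therefore left with integrals of the form \eqref{dens}, with $\alpha=n\kappa$.

In a factor $z_\sigma$ at frequency $k_j$, the weight $|k_j|^{-1}$ is comparable to $|p|^{-1}$. For fixed $p$, the variable $k_j-p$ enters the phase exactly as $k_j$ does in $e_\sigma$. We may thus estimate the integral for fixed $p$ and then integrate against $dp/|p|$, at the cost of a logarithm. We call this \emph{freezing} the factor.

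For \eqref{c2}, we freeze every factor $z_\pm$ and use Lemma \ref{sublevel}(a). The result is $N^{1+}\ve^{2-4\kappa}$, which suffices because $N\le K$. For \eqref{c3}, we freeze every factor $z_\pm$ and fix all but three of the remaining frequencies, at the cost of $K^{n-3}$. We then sum Lemma \ref{sublevel}(c) over $N$.

Estimate \eqref{c1} is trivial for $N=1$. For $N\ge2$ there are three types of terms.

\smallskip
\noindent\emph{Control of $e_\sigma*_Ne_\sigma$.} If $k_1\notin I_k$, then $|k_1^2-k_2^2|\gtrsim|k|N$. By Lemma \ref{sublevel}(b), this region contributes $|k|(|k|N)^{-1+2\kappa}N^{0+}\lesssim N^{-1+}$. If $k_1\in I_k$, then $N\le|k|\lesssim N$. We use $\jb y^{-1+2\kappa}\le N^{3\kappa}\jb y^{-b}+N^{-3+6\kappa}$ and obtain
\[
N^{3\kappa}k^2z_\sigma+N^{-1+}\lesssim N^{-1+}(1+Z).
\]

\noindent\emph{Control of $z_\sigma*_Ne_\sigma$.} Let $k_1$ be the frequency of $z_\sigma$. If $|k_1|>N/2$, the weight is $\mathcal O(N^{-1})$, and Lemma \ref{sublevel}(c) applies to $(p,k_1-p,k_2)$. If $|k_1|\le N/2$, then $|k_2|\ge N$. We freeze $z_\sigma$ and apply Lemma \ref{sublevel}(b) with $r\sim N^2$. In both cases the contribution is $|k|N^{-2+}\lesssim N^{-1+}$.

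\smallskip
\noindent\emph{Control of $z_\sigma*_Nz_\sigma$.} We freeze the factor of lower frequency and argue as in the case $|k_1|>N/2$ above.
\end{proof}

Let $Q_L$ be the part of $Q$ in which $|k|,|k_1|,|k_2|\le L$.

\begin{prop}\label{XY}
Let $0\le\rho<\frac12$ be independent of $s$. For large $s$,
\begin{align}
\|\jb k^{1-}Q(a,a')\|_Y&\lesssim|I|^\kappa\|a\|_X\|a'\|_X,\label{q1}\\
\|(Q-Q_L)(a,a)\|_Y&\lesssim L^{-1/2}\|a\|_X^2,\label{q2}\\
\|Q(a,a)\|_Y&\lesssim|I|^\kappa\|\jb k^{-\rho}a\|_X^2,\label{q3}\\
\|P_n(a)\|_Y&\lesssim\ve^{1-}\|a\|_X^n\qquad(2\le n\le24).\label{q4}
\end{align}
If $\varpi\geq1$ satisfies $\varpi(k_1+k_2)\lesssim\varpi(k_1)+\varpi(k_2)$, then also
\begin{equation}\label{q5}
\|\varpi Q(a,a)\|_Y\lesssim|I|^\kappa\|a\|_X\|\varpi a\|_X,\qquad\|\varpi P_n(a)\|_Y\lesssim\ve^{1-}\|a\|_X^{n-1}\|\varpi a\|_X .
\end{equation}
\end{prop}

\begin{proof}
Since $\one_J\prod a_j=\prod\one_Ja_j$, we can insert \eqref{lin2} for every factor and apply Lemma \ref{conv}. Let $n=2$ and $|m|\le|k|$. By \eqref{c1} and \eqref{c2}, the dyadic piece $N$ of $\Pi_m(a^{\sigma_1},a'^{\sigma_2})$ has $Y$ norm
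\[
\lesssim N^{-1+}|I|^\kappa\|a\|_X\|a'\|_X .
\]
It is supported in $|k|\le4N$. Summation in $N$ gives \eqref{q1}--\eqref{q3}. It also gives \eqref{q4} for $n=2$ and $\sigma_1=\sigma_2$, where the symbol has the additional factor $\ve^{1-}N$.

If $\sigma_1\ne\sigma_2$, each convolution of two majorants with the same sign carries a factor $\mathcal O(\ve N)$ from \eqref{lin2}. So $N^{-1+}$ can be replaced by $\ve^{1-}$, and \eqref{q4} follows again. For $n\ge3$, \eqref{c3} gives $\ve^{2n-5-}\ve^{3-n-}=\ve^{n-2-}$. Only the sizes of the symbols were used, so \eqref{q5} follows by moving $\varpi$ to one of the factors.
\end{proof}

\section{A priori estimates}\label{S3}

\subsection{Estimates for the KdV equation}
The next proposition is what allows $T$ to be arbitrary in Theorem \ref{main}.

\begin{prop}\label{KdVbound}
Let $q$ solve \eqref{KdV} with a real datum $q_0\in H^\infty$ such that $\|\hat q_0\|_{L^\infty}\le A_0$. Then $\|\hat q(\tau)\|_{L^\infty}\le A(A_0,T)$ for $0\le\tau\le T$.
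\end{prop}

\begin{proof}
We take the sign $+$, and allow constants to depend on $A_0$ and $T$. The profile $f=e^{i\tau\omega_0}\hat q$ satisfies
\begin{equation}\label{profile}
f(\tau,k)-f(0,k)=-\frac{3ik}{8\pi}\int_{k_1+k_2=k}\int_0^\tau e^{i\tau'\Omega}f(\tau',k_1)f(\tau',k_2)\,d\tau',\qquad\Omega=-\tfrac12kk_1k_2 .
\end{equation}
We use the local theory of \cite{KPV} in Bourgain spaces at the level $H^{-5/8}$, its persistence of regularity, and the global bounds of \cite{CKSTT}. They provide an absolute constant $d\in(0,\frac1{10}]$ with the following property. Let $b_0=\frac12+d$, $\varsigma\in(\frac12,\frac58]$, and $F(k)=\|f(\cdot,k)\|_{H^{b_0}(0,T)}$. Then $\|\jb k^{-\varsigma}F\|_{L^2}$ is bounded in terms of $T$ and $\|q_0\|_{H^{-\varsigma}}$. We take $\varsigma=\frac12+\frac d{10}$, so that $\|\jb k^{-\varsigma}F\|_{L^2}\lesssim1$.

Multiplication by an element of $H^{b_0}(0,T)$ is bounded on $H^r(0,T)$ for $0\le r\le b_0$. Moreover,
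\begin{equation}\label{osc}
\Big\|\int_0^\tau e^{i\tau'\Omega}g\,d\tau'\Big\|_{L^\infty\cap H^{1-r}(0,T)}\lesssim\jb\Omega^{-r}\|g\|_{H^r(0,T)},\qquad0\le r\le1,
\end{equation}
by interpolation between $r=0$ and $r=1$.

\smallskip
\noindent\underline{Low frequencies.} If $|k|\le2$, then $\jb\Omega\gtrsim|k|\jb{k_1}\jb{k_2}$. By \eqref{osc} with $r=\varsigma$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{low}
\|f(\cdot,k)-f(0,k)\|_{L^\infty\cap H^{1-\varsigma}(0,T)}\lesssim|k|^{1-\varsigma}.
\end{equation}

\noindent\underline{High frequencies.} Let $N=|k|\ge2$. By symmetry we assume $|k_2|\le|k_1|$ in \eqref{profile}, and we distinguish three regions.

If $|k_2|\ge N^{-d}$, then $|\Omega|\gtrsim N^{1-d}\jb{k_1}\jb{k_2}$. By \eqref{osc} with $r=b_0$, the contribution is
\[
\lesssim N^{1-(1-d)b_0}N^{\varsigma-b_0}\le N^{\frac12-d}.
\]

If $N^{-1}\le|k_2|\le N^{-d}$, we write $f(\cdot,k_2)$ as $f(0,k_2)$ plus the term estimated in \eqref{low}. We apply \eqref{osc} with $r=b_0$ to the first part and with $r=1-\varsigma$ to the second. The contribution is at most a constant times
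\[
N\int\Big((N^2|k_2|)^{-b_0}+N^{2\varsigma-2}\Big)F(k-k_2)\,dk_2\lesssim N^{\varsigma-d}+N^{3\varsigma-1-\frac d2}\lesssim N^{\frac12-\frac d5}.
\]

If $|k_2|\le N^{-1}$, then $f(\cdot,k_2)$ is bounded by \eqref{low}, and the contribution is $\lesssim\int_0^\tau\sup_{|k_1-k|\le1}|f(\tau',k_1)|\,d\tau'$.

Gr\"onwall's lemma now gives $\|\jb k^{-\rho}\hat q(\tau)\|_{L^\infty}\lesssim1$ on $[0,T]$, with $\rho=\frac12-\frac d5$.

\smallskip
\noindent\underline{Conclusion.} We use Subsection \ref{multi} in the KdV case. All norms are finite, because $\widehat{q\partial_yq}$ is bounded. By \eqref{q3} and a continuity argument, $\|\jb k^{-\rho}\hat q\|_X\lesssim1$ on every interval in $[0,T]$ of a length that depends only on $A_0$ and $T$. Then \eqref{q3} gives $\|\cL\hat q\|_Y\lesssim1$ on these intervals, and \eqref{lin1} ends the proof.
\end{proof}

\subsection{Estimates for high frequencies}
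In this subsection $U$ satisfies \eqref{H} and, for each fixed $j$,
\begin{equation}\label{decay}
\|U(t)\|_{W^{j,\infty}}\lesssim h(t):=\ve^{1-}\jb t^{-1/3}\quad\text{on }[0,T_*].
\end{equation}
Note that $\int_0^{T_*}h^2dt\lesssim\ve^{1-}$. Multipliers map $W^{j+C,\infty}$ to $W^{j,\infty}$. Hence Lemma \ref{expand} gives
\begin{equation}\label{coef}
\|c\|_{W^{j,\infty}}\lesssim h,\qquad\|c-c^{(1)}\|_{W^{j,\infty}}\lesssim h^2\qquad\text{for }c\in\cC .
\end{equation}

\begin{prop}\label{high}
If in addition $\|U_0\|_{W^{2s,1}}\le\ve$, then for large $N$ and $t\le T_*$,
\[
\|\one_{N\le|D|\le2N}U(t)\|_{L^2}\lesssim\ve^{-3}N^{-\frac43s+C}.
\]
\end{prop}

We begin with a linear estimate. Let $\Sigma^r$ be the class of smooth $2\times2$ matrices $\beta(\theta,\xi)$ that are supported in $\{\xi\ge10,\ |\theta|\le\xi/10\}$ and satisfy $|\partial_\theta^i\partial_\xi^j\beta|\lesssim\jb\theta^{C}\xi^{r-j}$ for fixed $i,j$. For a real function $c$, define
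\[
\widehat{\Op(\beta,c)y}(\xi')=\frac1{2\pi}\int\beta\Big(\xi'-\xi'',\frac{\xi'+\xi''}2\Big)\hat c(\xi'-\xi'')\hat y(\xi'')\,d\xi'' .
\]
The adjoint is $\Op(\beta^*,c)$, where $\beta^*(\theta,\xi)$ is the conjugate transpose of $\beta(-\theta,\xi)$. The Weyl symbol of $\Op(\beta,c)$ is $\beta(D,\xi)c(x)$, and each fixed $S^r_{1,0}$ seminorm of it is $\mathcal O(\|c\|_{W^{C,\infty}})$. We use the standard calculus for orders between $-\frac12$ and $1$ only, so a fixed number of seminorms suffices.

Choose a real scalar cutoff $\chi\in\Sigma^0$, even in $\theta$, that equals $1$ for $\xi\ge20$ and $|\theta|\le\xi/20$. Let $\Lambda$ be a positive even multiplier whose symbol is $|\xi|^{1/2}$ for $|\xi|\ge1$. Set $\mathsf J=\operatorname{diag}(1,-1)$ and
\[
\Theta(\xi)=\Big(\frac{1+\xi^2}{N^2+\xi^2}\Big)^{3s/2}.
\]

\begin{lemma}\label{energy}
Let $y\in C^1([0,T_*];H^1(\R;\mathbb C^2))$ solve $\partial_ty+i\mathsf J\Lambda y=\cB y+f$, where
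\[
\cB=\Op(-i\xi\chi,c_1)+\Op(-i\xi^{1/2}\chi\mathsf J,c_2)+\sum_{j=3}^C\Op(\beta_j,c_j),
\]
with real $c_j\in\cC$ and $\beta_j\in\Sigma^0$. Assume that for each $j\ge3$, either the diagonal entries of $\beta_j(0,\xi)$ are purely imaginary, or the symbols $\ell_\pm$ of $c_j^{(1)}$ vanish at the origin. Then, uniformly in $N$,
\[
\|\Theta(D)y(t)\|_{L^2}\lesssim\|y(0)\|_{L^2}+\int_0^t\|\Theta(D)f\|_{L^2}\,dt' .
\]
\end{lemma}

\begin{proof}
Conjugation by $\Theta(D)$ multiplies each symbol by $\Theta(\xi+\frac\theta2)/\Theta(\xi-\frac\theta2)$. Since $|\partial^j\log\Theta|\lesssim\jb\xi^{-j}$ for $j\ge1$, this adds elements of $\Sigma^0$ that vanish at $\theta=0$, with bounds independent of $N$. The hypotheses are preserved, so it suffices to treat $\Theta=1$.

The first two terms of $\cB$ are skew-adjoint. By \eqref{coef},
\[
\cB+\cB^*=\sum_\sigma\Op(\gamma_\sigma,u^\sigma)+\mathcal O_{L^2\to L^2}(h^2),\qquad\gamma_\sigma\in\Sigma^0 .
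\]
By hypothesis, the diagonal entries of $\gamma_\sigma$ vanish at $\theta=0$. We index the entries by $\iota,\iota'=\pm1$ and set
\[
\Phi_\sigma^{\iota\iota'}=-\sigma\omega(\theta)+\iota\sqrt{\xi+\theta/2}-\iota'\sqrt{\xi-\theta/2},\qquad \Gamma_\sigma^{\iota\iota'}=i\gamma_\sigma^{\iota\iota'}/\Phi_\sigma^{\iota\iota'}.
\]
If $\iota\ne\iota'$, then $|\Phi|\ge\sqrt\xi$ on the support. If $\iota=\iota'$, then $\Phi/\theta$ is smooth, and on the support
\[
|\Phi/\theta|\ge(1+|\theta|)^{-1/2}-\xi^{-1/2}\ge\tfrac12(1+|\theta|)^{-1/2}.
\]
Thus $\Gamma_\sigma\in\Sigma^0$, and its off-diagonal part is in $\Sigma^{-1/2}$.

Let $\cS=\sum_\sigma\Op(\Gamma_\sigma,u^\sigma)$ and $E=\operatorname{Re}((1+\cS)y,y)_{L^2}$. As $\|\cS\|\lesssim h$, we have $E\sim\|y\|_{L^2}^2$. Up to $\mathcal O(\|f\|_{L^2}\|y\|_{L^2})$, the derivative of $E$ is $\operatorname{Re}((\mathcal I+\mathcal{II})y,y)_{L^2}$, where
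\[
\mathcal I=\cB+\cB^*+\partial_t\cS+i[\mathsf J\Lambda,\cS],\qquad\mathcal{II}=[\cS,\cB]+(\cB+\cB^*)\cS .
\]
\underline{Control of $\mathcal I$.} We insert \eqref{diag} in $\partial_t\cS$. The terms that are linear in $u^\pm$ cancel by the choice of $\Gamma_\sigma$, and the rest is $\mathcal O(h^2)$ by \eqref{coef}.

\noindent\underline{Control of $\mathcal{II}$.} The part of $\cB$ of order one is scalar, so its commutator with $\cS$ has order zero. The part of order $\frac12$ is diagonal, and the off-diagonal part of $\cS$ has order $-\frac12$. This commutator also has order zero. The other terms are products of operators of order zero. Hence $\|\mathcal{II}\|\lesssim h^2$.

We conclude by Gr\"onwall's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
Write $f\equiv0$ if, for each fixed $j$ and uniformly in $t$,
\[
\|f\|_{H^j}\lesssim N^{-\frac23s+C},\qquad\|\one_{|D|\ge CN^{3/4}}f\|_{H^j}\lesssim N^{-\frac43s+C}.
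\]
This implies $\|\Theta(D)f\|_{L^2}\lesssim N^{-\frac43s+C}$. Since $\frac23+\frac34>\frac43$, the property is preserved by multipliers and by multiplication with elements of $\cC$. For the same reason,
\begin{equation}\label{crit}
\|f\|_{H^{s-C}}\lesssim N^{-\frac23s+C}\quad\Longrightarrow\quad f\equiv0 .
\end{equation}

\noindent\underline{Step 1:} \emph{Linearization.} Let $S$ be a smooth Fourier cutoff to $|\xi|\lesssim N^{2/3}$, and set $\dot U=(1-S)U$. Then $\|\dot U\|_{H^j}\lesssim N^{-\frac23s+C}$. Let $F(U)$ be any of the right sides or fluxes in \eqref{WW}--\eqref{DDK}. We claim that
\[
(1-S)F(U)-dF(U)\dot U=\big[F(U)-F(SU)-dF(U)\dot U\big]+\big[F(SU)-SF(U)\big]\equiv0 .
\]
By (DN), the first bracket is $\mathcal O(N^{-\frac43s+C})$ in $H^j$. The second equals $F(SU)-F(U)+(1-S)F(U)$, which is $\mathcal O(N^{-\frac23s+C})$. Above frequency $N^{3/4}$ only $F(SU)$ contributes to it. Lemma \ref{smoothing} and Moser's estimates give
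\[
\|F(SU)\|_{H^r}\le A_r\|SU\|_{H^{r+C}}\lesssim N^{\frac23r+C}.
\]
Taking $r=16s$ proves the claim. Hence $\dot U$ solves the equation linearized at $U$, modulo $\equiv$.

\smallskip
\noindent\underline{Step 2:} \emph{Symmetrization.} For \eqref{WW}, take $B,V$ from \eqref{shape} with $f=v$, and let $\phi=\partial_x^{-1}\dot v-B\dot\eta$. The linearized equations take the usual form
\begin{equation}\label{good}
\partial_t\dot\eta+\partial_x(V\dot\eta)-|D|\phi\equiv0,\qquad\partial_t\phi+V\partial_x\phi+\alpha^2\dot\eta\equiv0,
\end{equation}
with $\alpha=(1+\partial_tB+V\partial_xB)^{1/2}$. Here $G[\eta]\phi$ was replaced by $|D|\phi$, using Lemma \ref{smoothing} and \eqref{crit}. For $y_1=\alpha\dot\eta$ and $y_2=\Lambda\phi$ we obtain
\begin{equation}\label{sym}
\begin{aligned}
\partial_ty_1-\Lambda y_2&\equiv(\alpha-1)\Lambda y_2-\partial_x(Vy_1)+c_3y_1,\\
\partial_ty_2+\Lambda y_1&\equiv-\Lambda((\alpha-1)y_1)-\Lambda(V\partial_x\Lambda^{-1}y_2),
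\end{aligned}
\end{equation}
where $c_3=(\partial_t\alpha+V\partial_x\alpha)/\alpha$. The functions $V$, $\alpha-1$ and $c_3$ belong to $\cC$. The linear part of $c_3$ is a time derivative along the linear flow. Its symbols therefore contain the factor $\omega$ and vanish at the origin. We set $y=\one_{D>0}(y_1+iy_2,\,y_1-iy_2)$.

For \eqref{HP}, the linearized equations are again \eqref{good}, with $(\dot\eta,\phi,V,\alpha^2)$ replaced by $(\dot w,\partial_x^{-1}\dot\eta,w,1+\eta)$. We define $y$ in the same way.

For \eqref{W}, we have $\partial_t\dot u^\pm\pm i\omega(D)\dot u^\pm\equiv\mp\frac32\partial_x(u^\pm\dot u^\pm)$. We treat $y=\one_{D>0}(\dot u^+,0)$ and $y=\one_{D>0}(0,\dot u^-)$ separately.

For \eqref{DDK}, let $y_1=\dot\eta$, $y_2=\Lambda\dot w$ and $y=\one_{D>0}(y_1+y_2,\,y_1-y_2)$. On positive frequencies,
\[
\partial_ty_1+i\Lambda y_2\equiv-iwy_1-i\eta\Lambda^{-1}y_2,\qquad\partial_ty_2+i\Lambda y_1\equiv-i\Lambda(w\Lambda^{-1}y_2).
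\]

\noindent\underline{Step 3:} \emph{Conclusion.} Every term on these right sides has the form $p_1(D)\big(c\,p_2(D)g\big)$, with $c\in\cC$ and $\|g\|_{H^j}\lesssim N^{-\frac23s+C}$. On positive frequencies we replace it by $\Op(\beta,c)g$, where $\beta=\chi\,p_1(\xi+\frac\theta2)p_2(\xi-\frac\theta2)$. In the difference the output frequency is $\mathcal O(\jb\theta)$, so the difference is $\equiv0$ by \eqref{crit}. Moreover, $\beta-\chi\,p_1(\xi)p_2(\xi)$ belongs to $\Sigma^0$ and vanishes at $\theta=0$.

Thus $y$ satisfies the hypotheses of Lemma \ref{energy} with $f\equiv0$. For \eqref{sym} we have $c_1=V$ and $c_2=\alpha-1$. For \eqref{W} we have $c_1=\pm\frac32u^\pm$ and $c_2=0$. For \eqref{DDK} we have $c_1=c_2=0$, and all the symbols are purely imaginary. Since $\|y(0)\|_{L^2}\lesssim N^{-\frac23\cdot2s+C}$, the lemma gives
\[
\|\one_{D\ge N/10}\,y(t)\|_{L^2}\lesssim\ve^{-3}N^{-\frac43s+C}.
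\]
The functions $y_1,y_2,\dot u^\pm$ are real, so this also bounds their negative frequencies. Finally, $\dot U$ is recovered from them by multipliers and by multiplication with elements of $\R+\cC$. The parts of these coefficients above frequency $N/10$ contribute only $\mathcal O(N^{-\frac53s+C})$.
\end{proof}

\section{Estimates for the difference of two solutions}\label{S4}

\begin{Def}
We call $a$ a \emph{$\gamma$-solution} on $[0,T']$ if $a$ and $\cL a$ are bounded and
\[
\|\cL a-Q(a,a)\|_Y\le\gamma(1+\|a\|_X)^{24}
\]
on every subinterval of length at most one. The same definition is used in the KdV case.
\end{Def}

\begin{lemma}\label{stab}
For all $A,T$ there is $A'$ with the following property. Let $a,a'$ be $\gamma$-solutions on $[0,T']\subset[0,T]$, with $\sup|a'|\le A$ and $\|a(0)-a'(0)\|_{L^\infty}\le\gamma\le1/A'$. Then $\sup|a-a'|\le A'\gamma$, and $\|a\|_X\le A+2$ on every subinterval of length at most $1/A'$.
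\end{lemma}

\begin{proof}
Suppose that $\|a(\tau_0)\|_{L^\infty}\le A+1$. By \eqref{q1},
\[
\|a\|_X\le A+1+\mathcal O(|I|^\kappa)\|a\|_X^2+\gamma(1+\|a\|_X)^{24}.
\]
If $|I|$ and $\gamma$ are small in terms of $A$, continuity in $\tau_1$ gives $\|a\|_X\le A+2$, and likewise for $a'$. Since $Q(a,a)-Q(a',a')=Q(a-a',a+a')$, another use of \eqref{q1} gives
\[
\|a-a'\|_X\le2\|a(\tau_0)-a'(\tau_0)\|_{L^\infty}+4\gamma(A+3)^{24}.
\]
We apply \eqref{lin1} and iterate. The number of steps depends only on $A$ and $T$.
\end{proof}

\begin{prop}\label{compare}
Let $a$ be an $\ve^{1/2}$-solution on $[0,T']\subset[0,T]$, with $|a(0)|\le A_0$ and $a^\sigma(0,-k)=\overline{a^\sigma(0,k)}$. Let $q^\sigma_\ve$ solve \eqref{KdV} with $\hat q^\sigma_\ve(0)=a^\sigma(0)$. Then
\[
\sup_{\tau\le T',\,|k|\le K}\big|e^{i\sigma\tau\omega_\ve}a^\sigma-e^{i\sigma\tau\omega_0}\hat q_\ve^\sigma\big|\longrightarrow0\quad\text{as }\ve\to0,
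\]
at a rate that depends only on $A_0$, $T$ and $s$. In particular, $\sup|a|\le A(A_0,T)+1$ for small $\ve$.
\end{prop}

\begin{proof}
By Proposition \ref{KdVbound}, $|\hat q_\ve^\sigma|\le A(A_0,T)$. Fix a large $L$ and consider the equation $\cL a_L=Q_L(a_L,a_L)$ with datum $a(0)$. Its profile satisfies an ordinary differential equation in $L^\infty$. We denote the solution by $a_L$, and by $g_L$ in the KdV case. By \eqref{q2}, both are $\mathcal O(L^{-1/2})$-solutions as long as they exist. Lemma \ref{stab} in the KdV case shows that $g_L$ exists on $[0,T]$ and that $|g_L-\hat q_\ve|\lesssim L^{-1/2}$.

By \eqref{taylor}, the profiles $e^{i\sigma\tau\omega_\ve}a_L^\sigma$ and $e^{i\sigma\tau\omega_0}g_L^\sigma$ solve the same equation, except that the phases differ by $\mathcal O(\ve^2L^5)$. By Gr\"onwall's lemma, $a_L$ exists on $[0,T]$ for small $\ve$, and the two profiles differ by at most $A_L\ve^2$. In particular $|a_L|\le A(A_0,T)+1$.

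Now Lemma \ref{stab} gives $|a-a_L|\lesssim L^{-1/2}+\ve^{1/2}$, with a constant independent of $L$. We let $\ve\to0$ and then $L\to\infty$.
\end{proof}

\section{Proof of the main results}\label{S5}

\begin{proof}[Proof of Theorem \ref{main}]
We have $|\hat U_0|\lesssim\ve\jb\xi^{-2s}$. By (LWP), the solution exists and satisfies \eqref{H} for a short time. Let $[0,T_*]\subset[0,T/\ve^3]$ be any interval on which this is the case. The constants below do not depend on $T_*$.

\smallskip
\noindent\underline{Step 1:} \emph{Frequencies below $R$.} Define $a$ by \eqref{defa}, so that $|a(0)|\lesssim1$. By Lemma \ref{reduced} and \eqref{H}, $\cL a$ is bounded, and hence so is $a$. By \eqref{q4}, $a$ is an $\ve^{1-}$-solution. Proposition \ref{compare} gives $\sup|a|\lesssim1$, and Lemma \ref{stab} with $a'=a$ gives $\|a\|_X\lesssim1$ on intervals of a length independent of $\ve$. Since $\jb k^{-1}\gtrsim\ve^{1+\kappa}$, estimates \eqref{q1}, \eqref{q4} and \eqref{lin1} yield
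\begin{equation}\label{tail}
|e^{i\sigma\tau\omega_\ve}a^\sigma(\tau,k)-a^\sigma(0,k)|\lesssim\jb k^{-1+}.
\end{equation}

\noindent\underline{Step 2:} \emph{Decay.} For fixed $j$, \eqref{H} implies
\begin{equation}\label{rest}
\|u^\sigma-\one_{|D|\le R}\tilde u^\sigma\|_{H^j}\lesssim\ve^{2-}.
\end{equation}
Together with \eqref{tail}, this gives
\[
\|U-U_\lin\|_{W^{j,\infty}}\lesssim\ve^{2-}\Big(1+\int_{|k|\le K}\jb k^{-1+}dk\Big)\lesssim\ve^{2-}.
\]
As $\ve\lesssim\jb t^{-1/3}$, the dispersive estimate \eqref{disp} proves \eqref{decay}.

\smallskip
\noindent\underline{Step 3:} \emph{The high Sobolev norm.} Let $N_*=\ve^{-16/s}<R$ and $\varpi(k)=\min(\jb{\ve k},N_*)^{s+4}$. Then $\varpi\le\ve^{-17}$, so the remainder in Lemma \ref{reduced} satisfies $|\varpi r|\lesssim1$. Also $|\varpi a(0)|\lesssim1$. By \eqref{q5} and Step 1,
\[
\|\varpi a\|_X\lesssim1+\|\varpi a(\tau_0)\|_{L^\infty}+(|I|^\kappa+\ve^{1-})\|\varpi a\|_X .
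\]
On short intervals we absorb the last term, and iteration gives $|\varpi a|\lesssim1$. Moreover, $|\widehat{(u^\sigma)^2}|\lesssim\ve^{2-}\jb\xi^{-s}$ by \eqref{H}. Hence
\[
|\widehat{u^\sigma}(t,\xi)|\lesssim\ve\jb\xi^{-s-4}\qquad\text{for }|\xi|\le N_* .
\]
The same argument applies with $s+5$ in place of $s+4$, which covers the half derivative lost in passing from $u^\pm$ to $v$. For $N\ge N_*$ we have $N^{-s/4}\le\ve^4$, so Proposition \ref{high} gives
\[
\|\one_{N\le|D|\le2N}U\|_{L^2}\lesssim\ve N^{-\frac{13}{12}s+C}\le\ve N^{-s-4}.
\]
Altogether, $\|U(t)\|_{H^{s+3}}\lesssim\ve$ on $[0,T_*]$.

\smallskip
\noindent\underline{Step 4:} \emph{Existence.} For small $\ve$, this bound strictly improves \eqref{H}. It also allows us to apply (LWP) at any time in $[0,T_*]$. By continuity, the solution exists and satisfies \eqref{H} on $[0,T/\ve^3]$. Steps 2 and 3 then give \eqref{bounds}, provided that $s$ is so large that $C\kappa\le\nu$.

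\smallskip
\noindent\underline{Step 5:} \emph{The error.} Let $a$ and $a'$ be associated with $U$ and $U'$ by \eqref{defa}. Both are bounded $\ve^{1-}$-solutions, and $|a(0)-a'(0)|\lesssim\ve$. Lemma \ref{stab} gives $|a-a'|\lesssim\ve^{1-}$. Thus the Fourier transforms of $\tilde u^\sigma$ and $\tilde u'^\sigma$ differ by $\mathcal O(\ve^{2-})$ on $|\xi|\le R$. With \eqref{rest}, this proves \eqref{error}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{front}]
Theorem \ref{main} applies after multiplying $\ve$ and $T$ by constants. The functions $a^\sigma(0,k)$ are uniformly bounded and converge pointwise to $M_\sigma$. Hence $q_\ve^\sigma(0)\to M_\sigma\delta_0$ in $H^{-5/8}$, and so $q^\sigma_\ve\to q^\sigma$ in $C([0,T];H^{-5/8})$. By Proposition \ref{compare} and \eqref{taylor},
\[
e^{i\sigma\tau k/\ve^2}\big(a^\sigma(\tau)-e^{-i\sigma\tau\omega_\ve}a^\sigma(0)\big)\longrightarrow\hat q^\sigma(\tau)-\hat q^\sigma_\lin(\tau)
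\]
in $L^2_{\rm loc}(\R_k)$, uniformly for $\tau\le T$. By \eqref{tail}, the convergence holds in $L^2(\R_k)$. We return to the original variables and use \eqref{rest} and $\eta=u^++u^-$. This gives \eqref{front1}.

In the variable $y$ of \eqref{front2}, the function $q^--q^-_\lin\in L^2$ is translated by $2\tau/\ve^2$, so it tends to zero locally. It remains to treat the linear part. If $u^\sigma(0)=\ve\varphi^\sigma$, its contribution is
\[
\frac1{2\pi}\sum_\sigma\int e^{i(ky+\tau k/\ve^2-\sigma\tau\omega_\ve(k))}\,\hat\varphi^\sigma(\ve k)\,dk .
\]
By \eqref{disp} and density, we may assume that $\hat\varphi^\sigma\in C_c^\infty$. For bounded $y$ and large $L$, the derivative of the phase is monotone on each half of $\{L\le|k|\lesssim1/\ve\}$ and has size $\gtrsim k^2$. This region contributes $\mathcal O(L^{-2})$. On $|k|\le L$ we pass to the limit using \eqref{taylor}, and the term $\sigma=-$ disappears by the Riemann--Lebesgue lemma. So the sum converges locally uniformly to $q^+_\lin(\tau,y)$.
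\end{proof}

\begin{proof}[Proof of Corollary \ref{soliton}]
By \eqref{front2}, only the behavior of $q^+$ for large times is needed. This is a classical computation. The function $p(t,y)=-\frac32q^+(6t,y)$ solves $p_t-6pp_y+p_{yyy}=0$ with datum $-2\varkappa\delta_0$, where $\varkappa=\frac34M_+$.

For data in $C_c^\infty$, the inverse scattering transform gives $p=-2\partial_y^2\log\det(1+\mathbb F_{t,y})$ for $t>0$ (see for instance \cite{GR}). Here $\mathbb F_{t,y}$ acts on $L^2(0,\infty)$ with the kernel
\[
\frac1{2\pi}\int_{\operatorname{Im}k=\ell}\mathcal R(k)e^{8ik^3t+ik(2y+r+r')}dk ,
\]
where $\mathcal R$ is the reflection coefficient and the line lies above its poles. For mollifications of $-2\varkappa\delta_0$ we may take $\ell=2\varkappa$. On this line $\mathcal R$ converges boundedly to $i\varkappa/(k-i\varkappa)$, by the Volterra equation for the Jost solutions. The operator is an integral of rank one operators against a Gaussian weight. It therefore converges in trace norm, together with its derivatives in $y$. Hence the formula holds for the Dirac datum wherever the determinant does not vanish.

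Now move the line to $\ell=\varkappa/2$. The pole contributes a rank one operator of trace $\frac12e^{8\varkappa^3t-2\varkappa y}$. If $y-4\varkappa^2t$ is bounded, the remaining integral and its derivatives are $\mathcal O(e^{-3\varkappa^3t})$ in trace norm. Therefore
\[
p(t,4\varkappa^2t+y)\longrightarrow-2\varkappa^2\sech^2(\varkappa y+\tfrac12\log2)
\]
locally uniformly as $t\to\infty$, which is the claim.
\end{proof}

\section{Final comments}
The analysis of the frequencies below $R$ uses only that a model has the exact dispersion, a smooth nonlinearity whose quadratic part is in conservation form, and the correct self-interaction at frequency zero. This explains why the three models are equally accurate. Surface tension and two horizontal dimensions are not treated here. We also do not control how $\ve_0$ depends on $T$, so global existence for \eqref{WW} is not addressed.

\begin{thebibliography}{99}
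\small
\bibitem{AFM} M. J. Ablowitz, A. S. Fokas, Z. H. Musslimani, On a new non-local formulation of water waves, J. Fluid Mech. 562 (2006).
\bibitem{AD} T. Alazard, J.-M. Delort, Global solutions and asymptotic behavior for two dimensional gravity water waves, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{AL} B. Alvarez-Samaniego, D. Lannes, Large time existence for 3D water-waves and asymptotics, Invent. Math. 171 (2008).
\bibitem{BCL} J. L. Bona, T. Colin, D. Lannes, Long wave approximations for water waves, Arch. Ration. Mech. Anal. 178 (2005).
\bibitem{Ca} J. D. Carter, Bidirectional Whitham equations as models of waves on shallow water, Wave Motion 82 (2018).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$, J. Amer. Math. Soc. 16 (2003).
\bibitem{COS} S. Correia, F. Oliveira, J. D. Silva, Sharp local well-posedness and nonlinear smoothing for dispersive equations through frequency-restricted estimates, SIAM J. Math. Anal. 56 (2024).
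\bibitem{Cr} W. Craig, An existence theory for water waves and the Boussinesq and Korteweg--de Vries scaling limits, Comm. Partial Differential Equations 10 (1985).
\bibitem{DDK} E. Dinvay, D. Dutykh, H. Kalisch, A comparative study of bi-directional Whitham systems, Appl. Numer. Math. 141 (2019).
\bibitem{DST} E. Dinvay, S. Selberg, A. Tesfahun, Well-posedness for a dispersive system of the Whitham--Boussinesq type, SIAM J. Math. Anal. 52 (2020).
\bibitem{EW} M. Ehrnstr\"om, Y. Wang, Enhanced existence time of solutions to evolution equations of Whitham type, Discrete Contin. Dyn. Syst. 42 (2022).
\bibitem{Em1} L. Emerald, Rigorous derivation of the Whitham equations from the water waves equations in the shallow water regime, Nonlinearity 34 (2021).
\bibitem{Em2} L. Emerald, Rigorous derivation from the water waves equations of some full dispersion shallow water models, SIAM J. Math. Anal. 53 (2021).
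\bibitem{Em3} L. Emerald, Local well-posedness result for a class of non-local quasi-linear systems and its application to the justification of Whitham--Boussinesq systems, preprint (2022).
\bibitem{GR} S. Grudsky, A. Rybkin, Soliton theory and Hankel operators, SIAM J. Math. Anal. 47 (2015).
\bibitem{Gr} A. Gr\"unrock, On the hierarchies of higher order mKdV and KdV equations, Cent. Eur. J. Math. 8 (2010).
\bibitem{HS} J. L. Hammack, H. Segur, Modelling criteria for long water waves, J. Fluid Mech. 84 (1978).
\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim, D. Tataru, Finite depth gravity water waves in holomorphic coordinates, Ann. PDE 3 (2017).
\bibitem{HP} V. M. Hur, A. K. Pandey, Modulational instability in a full-dispersion shallow water model, Stud. Appl. Math. 142 (2019).
\bibitem{IKT} M. Ifrim, H. Koch, D. Tataru, Dispersive decay of small data solutions for the KdV equation, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
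\bibitem{IP} A. D. Ionescu, F. Pusateri, Global solutions for the gravity water waves system in 2d, Invent. Math. 199 (2015).
\bibitem{KT} M. Kamet, A. Tesfahun, Enhanced lifespan of solutions to Whitham--Boussinesq system with surface tension, arXiv:2609.23612.
\bibitem{KPV} C. E. Kenig, G. Ponce, L. Vega, A bilinear estimate with applications to the KdV equation, J. Amer. Math. Soc. 9 (1996).
\bibitem{KLPS} C. Klein, F. Linares, D. Pilod, J.-C. Saut, On Whitham and related equations, Stud. Appl. Math. 140 (2018).
\bibitem{La} D. Lannes, \emph{The water waves problem: mathematical analysis and asymptotics}, Math. Surveys Monogr. 188, AMS, 2013.
\bibitem{MKD} D. Moldabayev, H. Kalisch, D. Dutykh, The Whitham equation as a model for surface water waves, Phys. D 309 (2015).
\bibitem{Pa} M. O. Paulsen, Long time well-posedness of Whitham--Boussinesq systems, Nonlinearity 35 (2022).
\bibitem{PSTT} D. Pilod, S. Selberg, N. S. Taki, A. Tesfahun, Improved existence time for the Whitham equation and a Whitham--Boussinesq system, arXiv:2508.08809.
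\bibitem{SW} G. Schneider, C. E. Wayne, The long-wave limit for the water wave problem I. The case of zero surface tension, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Wh} G. B. Whitham, Variational methods and applications to water waves, Proc. Roy. Soc. London Ser. A 299 (1967).
\end{thebibliography}

\end{document}
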